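\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{booktabs}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\anc}{\operatorname{anc}}
\newcommand{\des}{\operatorname{des}}
\newcommand{\eps}{\varepsilon}

\title{Faster Shortcut Sets, and Exact Hopsets Beyond Folklore Sampling}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
Kogan and Parter (SODA '22) proved that $\Oish(n^2/D^3)$ shortcut edges reduce
the diameter of any $n$-node digraph to $D\le n^{1/3}$. Their construction costs a
factor of $D$ more than the size of its output, both in running time on sparse
graphs and in the two-party protocol of Bodwin and Samborska. We remove this
factor, up to $n^\eps$, for $D\le n^{1/4}$. For $D=n^{1/3}$ we reduce the running
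time from $\Oish(mn^{1/3})$ to $O(mn^{1/12+\eps})$, using $O(n^{13/12+\eps})$
shortcut edges.

The same method gives, to our knowledge, the first polynomial improvement over
folklore sampling for exact hopsets in unweighted graphs, directed or undirected.
The folklore bound of $\Oish(n^2/D^2)$ edges for hopbound $D$ is optimal for
weighted graphs. We beat it for every $D=n^\beta$ with $0<\beta<1/2$. For example,
hopbound $n^{1/3}$ needs only $O(n^{6/5+\eps})$ edges, where folklore uses $n^{4/3}$.

Both results rest on a dichotomy. When random pivots fail to break a graph into
very small cells, every path that they do not shortcut lies in one of a few thin
\emph{shells}, and we can recurse on a shell without cutting the path.
\end{abstract}

\section{Introduction}

This paper concerns two ways of adding edges to a graph so that its paths have
few hops.

\begin{definition}[Shortcut Sets \cite{Tho92} and Exact Hopsets]
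A \emph{$D$-shortcut set} of a digraph $G$ is a set $H$ of transitive closure edges
such that every reachable pair is joined in $G\cup H$ by a path of at most $D$
edges. An \emph{exact $D$-hopset} is a set $H$ of edges $(u,v)$, each of weight
$\dist_G(u,v)$, such that every reachable pair is joined in $G\cup H$ by a
\emph{shortest} path of at most $D$ edges.
\end{definition}

These objects underlie much of the work on parallel, distributed and streaming
algorithms for reachability and distances. A folklore sampling argument
\cite{UY91} builds either one with $\Oish(n^2/D^2)$ edges. For shortcut sets,
Kogan and Parter \cite{KP22a} lowered this to $\Oish(n^2/D^3)$ when $D\le n^{1/3}$.
Two problems have remained since then.

The first is to construct the better shortcut sets cheaply. The Kogan--Parter
algorithm searches the whole graph $\Oish(n/D^2)$ times. At $D=n^{1/3}$ this takes
$\Oish(mn^{1/3})$ time \cite{KP22b,KP23}, whereas almost-linear time algorithms
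reach only diameter about $n^{1/2}$ on sparse graphs \cite{JLS19}. Bodwin and
Samborska \cite{BS26} studied this obstacle in the two-party communication model,
where the edges are split between Alice and Bob. Their protocol performs the same
searches and uses $\Oish(n^2/D^2)$ bits.

The second is whether exact hopsets admit any improvement. Bodwin and Hoppenworth
\cite{BH23} showed that folklore sampling is optimal for them up to logarithmic
factors, but their graphs are weighted. For unweighted graphs the lower bounds are
weaker \cite{HXX25}, and folklore sampling has remained the best upper bound (see
the account in \cite{HRZ26}).

\begin{table}[htbp]
\centering
\begin{tabular}{lllll}
\toprule
\textbf{Diameter} & \textbf{Size} & \textbf{Time} & \textbf{Bits} & \textbf{Citation}\\
\midrule
$D\le n^{1/3}$ & $n^2/D^3$ & $mn/D^2$ & $n^2/D^2$ & \cite{KP22a,KP22b,KP23,BS26}\\
$D\le n^{1/4}$ & $n^2/D^3$ & $mn/D^3$ & $n^2/D^3$ & Theorem~\ref{thm:build}\\
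\midrule
$n^{1/3}$ & $n$ & $mn^{1/3}$ & $n^{4/3}$ & \cite{KP22a,KP22b,KP23,BS26}\\
$n^{1/3}$ & $n^{13/12}$ & $mn^{1/12}$ & $n^{13/12}$ & Theorem~\ref{thm:build}\\
\bottomrule
\end{tabular}
\caption{Constructions of shortcut sets by graph search, omitting factors of $n^\eps$.}
\end{table}

\subsection{Our Results}

\begin{theorem}[Main Result, Construction]\label{thm:build}
Fix $0<\beta\le1/2$ and $\eps>0$, and let
\[
\theta(\beta)=\begin{cases}1-3\beta & \text{if }\beta\le 1/4,\\
(1-2\beta)^2/(4\beta)&\text{if }\beta\ge1/4.\end{cases}
\]
Given a digraph with $n$ nodes and $m$ edges, an $n^\beta$-shortcut set with
$O(n^{1+\theta(\beta)+\eps})$ edges can be computed with high probability in
$O((m+n)n^{\theta(\beta)+\eps})$ time. If the edges are split between two players,
they can agree on such a set with high probability using
$O(n^{1+\theta(\beta)+\eps})$ bits.
\end{theorem}

For $D\le n^{1/4}$ this attains the Kogan--Parter size bound. The communication,
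and the running time on sparse graphs, are then within $n^\eps$ of that size bound.
Near $\beta=1/2$ the overhead vanishes quadratically: diameter $n^{1/2-x}$ takes
time $m\,n^{O(x^2)+\eps}$, where earlier tradeoffs on sparse graphs paid
$n^{\Omega(x)}$.

\begin{theorem}[Main Result, Exact Hopsets]\label{thm:hop}
Fix $0<\beta<1/2$ and $\eps>0$, and let
\[
h(\beta)=\begin{cases}
1+\frac19\bigl(\sqrt{9-8\beta}-2\sqrt\beta\bigr)^2&\text{if }\beta\le3/11,\\[2pt]
(8-6\beta)/5&\text{if }\beta\ge3/11.\end{cases}
\]
Every unweighted $n$-node graph, directed or undirected, has an exact
$n^\beta$-hopset with $O(n^{h(\beta)+\eps})$ edges.
\end{theorem}

We have $h(\beta)<2-2\beta$ throughout this range. Together with \cite{BH23}, this
separates unweighted from weighted graphs at every such hopbound. For instance,
$n^{1+x}$ edges give hopbound about $n^{1/2-5x/6}$ for $0<x\le 3/11$, where weighted
graphs can require $n^{1/2-x/2}$.

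As $\beta\to0$ we have $h(\beta)=2-\Theta(\sqrt\beta)$, and this form is correct for
digraphs. An exact hopset is also a shortcut set, and shortcut sets can require
$\Omega(n^{2d/(d+1)}D^{-d})$ edges for each integer $d$ \cite{HP18}. Taking
$d\approx\sqrt{2/\beta}$ gives a lower bound of $n^{2-O(\sqrt\beta)}$.

Neither problem is fully settled here. At $D=n^{1/3}$ we do not reach
almost-linear time, and for $n^{1/4}<D\le n^{1/3}$ our sets are larger than those
of Kogan and Parter. Theorem~\ref{thm:hop} is existential, and it gives no
improvement for hopsets of exactly linear size.

\subsection{Other Related Work}

Partitioning a graph by reachability from random pivots is due to Fineman
\cite{Fin18} and to Jambulapati, Liu and Sidford \cite{JLS19}. Ashvinkumar,
Bernstein, Probst Gutenberg and Saranurak \cite{ABPS26} stop that recursion early
and take transitive closures of the remaining blocks, as we do at the leaves of
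ours. Their algorithm, and that of Saha, Xu and Ye \cite{SXY26}, use matrix
multiplication and can be faster than ours on dense graphs. Hoppenworth, Li,
Mahabadi and Tarnawski \cite{HLMT26} store such blocks implicitly to obtain
streaming algorithms. Haeupler, Roeyskoe and Zhang \cite{HRZ26} show that the
particular edges chosen by Kogan and Parter can be expensive to certify. Our
algorithm chooses different edges, namely stars of the nodes it searches from.

We also borrow the random ranks of Cohen \cite{Coh97}, and the approximation of a
distribution by a logarithmic sample from Lipton and Young \cite{LY94}. Encoding
path length as an extra coordinate of the nodes is a standard device.

\section{Technical Overview}

\subsection{Construction Approach}

Sample about $K$ pivots, and group the nodes into \emph{cells} according to which
pivots they reach. A path meets about $K$ cells. If each cell were $K^3$ times
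smaller than the graph, then recursing on the cells would give diameter $n^{1/3}$
at almost no cost. The analysis of \cite{JLS19} guarantees only a factor of $K^2$.

Suppose that the cells are only $K^{2+\rho}$ times smaller than the graph, so that
there are about $K^{2+\rho}$ of them. Let $x$ be an early node of a path. Choose
nodes $z,z'$ in the cell of $x$ such that $z$ reaches $x$ and $x$ reaches $z'$.
If $z'$ reaches a later node of the path, then edges to and from $z'$ shortcut the
path. Otherwise the rest of the path lies in the \emph{shell} of nodes reachable
from $z$ but not from $z'$.

Since $z$ and $z'$ reach the same pivots, the shell holds only a $1/K$ fraction of
the graph. The path meets $K$ cells, so a $1/K$ fraction of the shells suffices.
That is $K^{1+\rho}$ shells, whose total size is $K^\rho$ times that of the graph.
Recursing on them shrinks the instance by a factor of $K$ \emph{without cutting the
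path}, and multiplies the work by $K^\rho$.

Small cells thus make cutting efficient, and large cells make shells cheap. A
potential function sets the threshold $\rho$ between the two cases at each call.

\subsection{Hopset Approach}

Pair each node of an unweighted graph with a time in $\{0,\dots,2\Lambda-1\}$.
Shortest paths of length at most $\Lambda$ then become chains in a partial order,
and each path appears $\Lambda$ times. We show that the cost of shortcutting this
order can be divided by $\Lambda$. With $\Lambda=D$, the Kogan--Parter bound would
give $(nD)^2/D^4$ edges, which is exactly the folklore bound. So we need a stronger
bound for the order.

We get one by splitting each shell further. If the part of a shell that lies below
the path is small, then the path can be isolated in a small set. If that part is
large, then many nodes define shells containing the path, and fewer shells are
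needed. The resulting sets need not be convex, which is why this bound is
existential.

\section{Preliminaries}

The notation $\Oish$ hides polylogarithmic factors whose exponents may depend on
fixed parameters. We take $n$ sufficiently large throughout.

\subparagraph{Orders.}
In a DAG, write $x\le y$ if $x$ reaches $y$, including the case $x=y$. For a node
set $U$, let $\anc_U(x)=\{z\in U:z\le x\}$ and $\des_U(x)=\{y\in U:x\le y\}$. Let
$[x,y]_U=\des_U(x)\cap\anc_U(y)$. The set $U$ is \emph{convex} if it contains every
node lying between two of its nodes. In that case $G[U]$ has the same reachability
relation on $U$ as $G$. The \emph{star of $z$ in $U$} consists of the edges from
$\anc_U(z)$ to $z$ and from $z$ to $\des_U(z)$.

\begin{definition}[Taut Chains]
Let $H$ be a set of edges in the transitive closure. A \emph{bypass} of a chain
$x_1<\dots<x_r$ is a path of at most two edges of $H$ from some $x_i$ to some $x_j$
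with $j\ge i+3$. The chain is \emph{$H$-taut} if it has no bypass.
\end{definition}

Subchains of a taut chain are taut. A path in $G\cup H$ with the fewest possible
edges is taut, so a bound on taut chains bounds the diameter.

\subparagraph{Weights and costs.}
Nodes have weights $w(v)\ge1$ of total at most $3n$. In the sequential algorithm
$w(v)=1+n\deg(v)/(m+n)$, and everywhere else $w\equiv1$. \emph{Sampling} a node from
a set means drawing it with probability proportional to its weight.

A \emph{sweep} of a convex set $U$ is a sequence of forward or backward searches in
$G[U]$ that together visit each node at most once. Its \emph{cost} is $w(U)$. A
sweep takes $O(w(U)(m+n)/n)$ time. Two players can perform it with $O(|U|\log n)$
bits, by announcing the unvisited neighbours of each node in turn.

Our algorithm accesses the edges only through sweeps, and we charge its other
bookkeeping to the cost as well. A computation of cost $c$ therefore takes
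$\Oish(c(m+n)/n)$ time, or $\Oish(c)$ bits with shared randomness.

\begin{lemma}[Localization]\label{lem:local}
Suppose that $w(\anc_U(x))\le t$ for all $x\in U$. Then $U$ can be partitioned into
parts of weight at most $8t$ so that every chain meets $O(\log^3n)$ parts. If $U$
is convex, then the parts are convex and can be found with high probability at cost
$\Oish(w(U))$. The same holds with descendants in place of ancestors.
\end{lemma}

\begin{proof}
Run $O(\log n)$ independent trials. In each, make every $v\in U$ a seed with
probability $1-e^{-w(v)/8t}$, and mark the ancestors of the seeds. Let $U'$ be the
set of nodes marked in at least half of the trials. It is closed under taking
ancestors in $U$. With high probability it contains every $x$ with
$w(\des_U(x))>8t$, and no $x$ with $w(\des_U(x))<2t$. Since
\[
\sum_{x\in U}w(x)\,w(\des_U(x))=\sum_{y\in U}w(y)\,w(\anc_U(y))\le t\,w(U),
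\]
we have $w(U')\le w(U)/2$. We partition $W=U\setminus U'$ and then repeat on $U'$,
for $O(\log n)$ rounds in all.

Give the nodes of $W$ independent uniform ranks in $[0,1]$. Assign each $x\in W$ to
its ancestor of least rank in $W$, and call that rank $r(x)$. This takes one sweep,
with the searches started in order of rank. Nodes with the same assignment form a
part. Each part has weight at most $8t$, and it is convex when $U$ is.

With high probability all ranks exceed $n^{-O(1)}$, and the following holds for a
large constant $c$ and each $x$. If $x$ has $a$ ancestors in $W$, then
$r(x)\le c\log n/a$, and only $O(\log n)$ of those ancestors have rank at most
$2c\log n/a$.

Now split any chain in $W$ into $O(\log n)$ groups according to
$\lfloor\log_2 r(x)\rfloor$. Let $y$ be the last node of a group. Every node of the
group is assigned to an ancestor of $y$ of rank at most $2r(y)$. So the group meets
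$O(\log n)$ parts, and the chain meets $O(\log^2n)$ parts in this round.
\end{proof}

\section{Shortcut Set Construction}

Both main theorems apply the same recursion to different steps. Fix small constants
$\delta,\mu>0$.

\begin{definition}[Step]\label{def:step}
A \emph{$(\rho,Q)$-step} takes a node set $U$ and a bound $s$ with
$w(U)\le s\le3n$. It returns a set $H_U$ of at most $n^\mu w(U)$ transitive closure
edges, and a list of \emph{children} $(U',s')$ with $\emptyset\ne U'\subseteq U$ and
$w(U')\le s'$. Each child is either a \emph{piece} or a \emph{copy}. We require:
\begin{enumerate}[(S1)]
\item Every child has $n^{\Omega(1)}\le s/s'\le n^\mu$.
\item $\sum_{\text{pieces}}w(U')+\sum_{\text{copies}}w(U')\,(s'/s)^{\rho+\delta}
      \le\Oish(w(U))$.
\item Let $\ell\ge1$ and let $\pi\subseteq U$ be an $H_U$-taut chain. Suppose that
$|\pi\cap U'|\le\ell\,(s'/s)^{1/Q}$ for every piece, and $|\pi\cap U'|\le\ell$ for
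every copy. Then $|\pi|\le\Oish(\ell)$.
\end{enumerate}
The hidden constants depend only on $\delta$ and $\mu$. A step is \emph{efficient}
if, for convex $U$, its children are convex and it can be computed with high
probability at cost $n^\mu w(U)$. An efficient step need only be defined on convex
sets.
\end{definition}

\begin{lemma}[Recursion]\label{lem:rec}
Let $1-\delta\le\rho_1\le1$. Let $Q:[0,\rho_1]\to[2,\infty)$ be smooth, with
$\rho\,Q(\rho)$ convex. Suppose that for every sufficiently small $\mu$, there is a
$(\rho,Q(\rho))$-step for every $\rho\in[0,\rho_1]$. Fix $0<\beta\le1/2$ and put
\[
\theta=\max_{0\le\rho\le\rho_1}\rho\,\bigl(1-Q(\rho)\beta\bigr).
\]
Then every $n$-node DAG has a set $H$ of $\Oish(n^{1+\theta+3\delta})$ transitive
closure edges such that all $H$-taut chains have $\Oish(n^{\beta+\delta})$ nodes.
If the steps are efficient, then $H$ can be computed with high probability at cost
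$\Oish(n^{1+\theta+3\delta})$.
\end{lemma}

\begin{lemma}[Shell Step]\label{lem:shell}
For all sufficiently small $\delta,\mu>0$ and every $\rho\in[0,1]$, there is an
efficient $(\rho,2+\rho)$-step.
\end{lemma}

We prove these lemmas in Sections~\ref{sec:rec} and~\ref{sec:shell}, after deriving
the first main theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:build} using Lemmas~\ref{lem:rec} and~\ref{lem:shell}]
Contract the strongly connected components. This takes linear time, or $\Oish(n)$
bits by \cite[Appendix B.1]{BS26}. Join a representative of each component to its
other nodes in both directions. A $D$-shortcut set of the resulting DAG, placed on
the representatives, then gives diameter at most $3D+2$ in $G$.

Apply Lemma~\ref{lem:rec} to the DAG with $\rho_1=1$ and $Q(\rho)=2+\rho$. The
maximum of $\rho(1-(2+\rho)\beta)$ is attained at
$\rho=\min\{1,(1-2\beta)/(2\beta)\}$, and it equals $\theta(\beta)$. Since $\theta$
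is continuous, it suffices to use $\beta-2\delta$ in place of $\beta$ and to take
$\delta$ small in terms of $\beta$ and $\eps$.
\end{proof}

\subsection{Implementation of the Recursion}\label{sec:rec}

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Let $g(\rho)=\rho\,Q(\rho)$ and $\Gamma=\max|g'|$. Choose
$\mu\le\min\{\delta,\,4\delta^2/(1+\Gamma)^2\}$. A call has a set $U$, a size bound
$s=n^S$, and a length exponent $A$. The root has $U=V$, $s=3n$ and $A=\beta$. Define
\[
\psi_{S,A}(\rho)=\rho S-g(\rho)A-\delta\rho^2,
\qquad
\Phi(S,A)=2\delta S+\max_{0\le\rho\le\rho_1}\psi_{S,A}(\rho).
\]
A call proceeds as follows.
\begin{itemize}
\item If $A\le0$ or $S\le0$, add the stars of all nodes of $U$ in $U$, and stop.
\item Otherwise let $\rho^*$ maximize $\psi_{S,A}$. Apply a
$(\rho^*,Q(\rho^*))$-step, and add $H_U$. Recurse on each child, writing
$s'=n^{S-x}$. A piece gets $A'=A-x/Q(\rho^*)$, and a copy gets $A'=A$.
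\end{itemize}
By (S1), the recursion has constant depth, and every call has $A>-\mu$.

\emph{Chains.} A taut chain in a leaf has at most $3\le3n^{A+\mu}$ nodes. By (S3)
and induction from the leaves, a taut chain in any call has $\Oish(n^{A+\mu})$
nodes. At the root this is the required bound.

\emph{The potential.} Consider a child of a call with $A>0$, and let $\psi$ and
$\psi'$ be the functions of the parent and the child. Since $g$ is convex,
$\psi(\rho)\le\psi(\rho^*)-\delta(\rho-\rho^*)^2$ for all $\rho$. The difference
$\psi'(\rho)-\psi(\rho)=-\rho x+g(\rho)(A-A')$ is $(1+\Gamma)x$-Lipschitz in $\rho$.
As $x\le\mu$, we get
\[
\max\psi'\le\psi'(\rho^*)+\frac{(1+\Gamma)^2x^2}{4\delta}\le\psi'(\rho^*)+\delta x.
\]
For a piece, $\psi'(\rho^*)=\psi(\rho^*)$, so $\Phi$ does not increase. For a copy,
$\psi'(\rho^*)=\psi(\rho^*)-\rho^*x$, so $\Phi$ decreases by at least
$(\rho^*+\delta)x$. By (S2), the sum of $w(U)n^{\Phi}$ over the calls at one depth
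therefore grows by a factor of $\Oish(1)$ per level. At the root this quantity is
$O(n^{1+\theta+2\delta})$.

\emph{Size and cost.} It remains to check that each call contributes
$O(w(U)n^{\Phi+\delta})$. An internal call contributes $n^\mu w(U)$, and it has
$\Phi\ge0$ by the choice $\rho=0$. A leaf contributes $O(w(U)n^S)$. If $S\le0$, the
choice $\rho=0$ gives $\Phi\ge2\delta S\ge S$. If $S>0$ and $A\le0$, the choice
$\rho=\rho_1$ gives $\Phi\ge S-\delta$.

There are polynomially many calls, so a union bound covers their random choices.
\end{proof}

\subsection{Implementation of the Shell Step}\label{sec:shell}

Let $K=n^{\mu/5}$ and $L=K^{\delta/2}$. We first build the cells.

\begin{lemma}[Cells]\label{lem:cells}
At cost $\Oish(Kw(U))$, with high probability we can partition a convex set $U$ into
convex cells, and give each cell $C$ a set $Z_C\subseteq U$ of $\Oish(L)$
\emph{hubs}, so that:
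\begin{enumerate}[(a)]
\item every chain meets $\Oish(K)$ cells;
\item every $x\in C$ satisfies $z\le x\le z'$ for some $z,z'\in Z_C$;
\item $w(\des_U(z)\setminus\des_U(z'))\le w(U)/K$ for all $z,z'\in Z_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sample $O(K\log n)$ pivots from $U$, and label each node by the set of pivots that
it reaches. Labels only shrink along a chain. Hence the label classes are convex,
and a chain meets $O(K\log n)$ of them. With high probability, every set
$\des_U(z)\setminus\des_U(z')$ of weight more than $w(U)/K$ contains a pivot. So (c)
holds whenever $z$ and $z'$ have the same label.

Refine each class $W$ as follows. Sample $O(L\log n)$ hubs from $W$. Let $W^-$ be
the set of nodes of $W$ with no hub among their ancestors. Let $W^+$ be the set of
remaining nodes with no hub among their descendants. The rest of $W$ becomes a
cell with these hubs, and it satisfies (b) and (c). All three sets are convex.

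With high probability, each node of $W^-$ has ancestors of weight at most $w(W)/L$
in $W$, and each node of $W^+$ has descendants of at most that weight. Apply
Lemma~\ref{lem:local} to $W^-$ and $W^+$, and refine the resulting parts in the same
way. Weights drop by a factor of $L/8$ in each round, so there are $O(1)$ rounds.
Each round multiplies the number of sets met by a chain by $O(\log^3n)$, which
gives (a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
Let $Q=2+\rho$, and apply Lemma~\ref{lem:cells}. Call a cell \emph{large} if its
weight exceeds $s/K^Q$. There are at most $K^3$ large cells. The \emph{shells} of a
large cell $C$ are the sets $\des_U(z)\setminus\des_U(z')$ with $z,z'\in Z_C$. They
are convex. The step returns the following.
\begin{itemize}
\item \emph{Edges.} The stars in $U$ of all hubs of large cells.
\item \emph{Pieces.} Each cell $C$ with $w(C)\le s/K^{Q-1}$, with size bound
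$s_C=\max\{w(C),s/K^Q\}$.
\item \emph{Copies.} Sample $O(K^{Q-1}\log n)$ nodes of $U$. Return the nonempty
shells of each large cell that contains a sampled node, with size bound $s/K$.
\end{itemize}
The cost and the number of edges are $\Oish(K^3L^2w(U))\le n^\mu w(U)$. Every child
has $K\le s/s'\le K^3$, which is (S1). The pieces are disjoint, and by (c) the
copies have total weight
\[
\Oish(K^{Q-1}L^2)\cdot w(U)/K=\Oish(K^{\rho+\delta}w(U)).
\]
This is (S2).

For nodes $x,y\in U$, let $M(x,y)$ be the union of the large cells that have a shell
containing both $x$ and $y$. With high probability, every set $M(x,y)$ of weight
more than $s/K^{Q-1}$ contains a sampled node. Assume that this holds.

To prove (S3), let $x_1<\dots<x_r$ be a taut chain satisfying its hypothesis. Let
$j$ be the first index for which the large cells meeting $x_1,\dots,x_j$ have total
weight more than $s/K^{Q-1}$. If there is no such index, put $j=r+1$.

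The prefix $x_1,\dots,x_{j-1}$ lies in $J=\Oish(K)$ cells. All of them are pieces,
and their size bounds sum to $\Oish(s/K^{Q-1})$. By H\"older's inequality, the
number of nodes in the prefix is at most
\[
\ell\sum_C(s_C/s)^{1/Q}
\le\ell\,J^{1-1/Q}\Bigl(\sum_C s_C/s\Bigr)^{1/Q}=\Oish(\ell).
\]

If $j+3>r$, we are done. Otherwise, take any $i\le j$ with $x_i$ in a large cell,
and hubs $z\le x_i\le z'$ of that cell. The star of $z'$ is in $H_U$ and the chain
is taut, so $z'\not\le x_r$. The shell $\des_U(z)\setminus\des_U(z')$ therefore
contains both $x_{j+3}$ and $x_r$.

It follows that $M(x_{j+3},x_r)$ has weight more than $s/K^{Q-1}$, so some copy
contains $x_{j+3}$ and $x_r$. By convexity that copy contains the whole suffix
$x_{j+3},\dots,x_r$, which thus has at most $\ell$ nodes. Hence
$r\le\Oish(\ell)+3+\ell$.
\end{proof}

\section{Exact Hopsets}

All node weights in this section are $1$. We use a stronger step, which is not
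efficient, and a reduction from hopsets to partial orders.

\begin{lemma}[Interval Step]\label{lem:interval}
For all sufficiently small $\delta,\mu>0$ and every $\rho\in[0,1-\delta]$, there is
a $\bigl(\rho,\,1+\frac1{1-\rho}\bigr)$-step on arbitrary node sets.
\end{lemma}

\begin{lemma}[Lifting]\label{lem:lift}
Let $\Lambda\le n$ be a positive integer, and let $1\le q\le n$. Suppose that every
partial order on at most $4n\Lambda/q$ elements has a set $H^*$ of at most $f$
comparable pairs such that all $H^*$-taut chains have at most $\ell$ elements. Then
every unweighted $n$-node graph has an exact $\Oish(\ell q)$-hopset with
$\Oish(f/\Lambda+n^2/\Lambda^2)$ edges.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hop} using Lemmas~\ref{lem:interval} and~\ref{lem:lift}]
Apply Lemma~\ref{lem:rec} with $Q(\rho)=1+1/(1-\rho)$, for which $\rho\,Q(\rho)$ is
convex. For $0<\gamma\le1/2$ and $u=1-\rho$,
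\[
\rho\bigl(1-Q(\rho)\gamma\bigr)=1-\frac{\gamma}{u}-u(1-\gamma)
\le\bigl(\sqrt{1-\gamma}-\sqrt\gamma\bigr)^2.
\]
We suppress factors of $n^{O(\delta)}$ for the rest of the proof. For orders on $N$
elements, the hypothesis of Lemma~\ref{lem:lift} thus holds with
\begin{equation}\label{eq:order}
\ell=N^\gamma,\qquad f=N^{1+(\sqrt{1-\gamma}-\sqrt\gamma)^2}.
\end{equation}

If $\beta\ge3/11$, take
\[
\Lambda=n^{(1+3\beta)/5},\qquad q=n^{(11\beta-3)/10},\qquad\gamma=1/5.
\]
Then $N=n^{(3-\beta)/2}$ and $f=N^{6/5}$. We get $\ell q=n^\beta$ and
$f/\Lambda=n^2/\Lambda^2=n^{(8-6\beta)/5}$.

If $\beta\le3/11$, let $b=h(\beta)-1$, so that $3b+4\sqrt{b\beta}+4\beta=3$. Take
$q=1$ and $\Lambda=n^{(1-b)/2}$. Then $N=n^S$ with $S=(3-b)/2$, and the equation for
$b$ says that $S-\beta=(\sqrt b+\sqrt\beta)^2$. With $\gamma=\beta/S$,
equation~\eqref{eq:order} gives $\ell=n^\beta$ and $f=Nn^b$. Hence
$f/\Lambda=n^2/\Lambda^2=n^{1+b}$.

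Since $h$ is continuous, the suppressed factors are absorbed by decreasing $\beta$
slightly and taking $\delta$ sufficiently small.
\end{proof}

\subsection{Implementation of the Interval Step}

This subsection proves Lemma~\ref{lem:interval}. Ancestors, descendants and
intervals are all taken inside $U$. Let $Q=1+1/(1-\rho)$, so that
$2\le Q\le1+1/\delta$. Let $K=n^\kappa$, where $\kappa>0$ is a constant that is
sufficiently small in terms of $\delta$ and $\mu$. Put
\[
L=K^{\delta/4},\qquad T=\lceil4Q/\delta\rceil+1,\qquad\eta=\frac1{8T},\qquad
K_i=KL^{T-i}\quad(1\le i\le T).
\]
Then $K_T=K$ and $K^{Q+1}\le K_1\le K^{Q+2}$.

\subsubsection{Slabs and Shells}

Define the height of $x$ to be $p(x)=|\anc(x)|-|\des(x)|$. For $z\le x$,
\[
p(x)-p(z)=|\anc(x)\setminus\anc(z)|+|\des(z)\setminus\des(x)|.
\]
Partition $U$ into $O(K_i)$ \emph{$i$-slabs} according to
$\lfloor p(x)K_i/s\rfloor$. Let $N_i(x)$ be the set of ancestors of $x$ in its own
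$i$-slab. Every $z\in N_i(x)$ satisfies
\begin{equation}\label{eq:close}
|\anc(x)\setminus\anc(z)|\le s/K_i
\qquad\text{and}\qquad
|\des(z)\setminus\des(x)|\le s/K_i.
\end{equation}
The \emph{$i$-shell} of a node $y$ is
\[
F_i(y)=\bigl\{z\le y:\ z\not\le z'\text{ for at least }\eta|N_i(y)|
\text{ nodes }z'\in N_i(y)\bigr\}.
\]
It has two properties:
\begin{equation}\label{eq:shell}
|F_i(y)|\le\frac{s}{\eta K_i},
\qquad\qquad
z\in F_i(y)\ \Longrightarrow\ [z,y]\subseteq F_i(y).
\end{equation}
The first follows from \eqref{eq:close} by counting the pairs $(z,z')$ with
$z\le y$, $z'\in N_i(y)$ and $z\not\le z'$. The second follows from transitivity.

\subsubsection{The Output of the Step}

\subparagraph{Edges.}
By random sampling, some set of $O(K_1\log n)$ nodes meets every interval with more
than $s/K_1$ nodes. Let $H_U$ consist of their stars in $U$.

\subparagraph{Pieces.}
Consider each $i$, each $i$-slab, and each $t=2^js/K_i^Q$ with $j\ge0$ and
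$t\le2s/K_i^{Q-1}$. Apply Lemma~\ref{lem:local} to the nodes $x$ of the slab with
$|N_i(x)|\le t$. Return the parts as pieces, with size bound $8t$.

\subparagraph{Copies.}
Consider each $i<T$ and each integer $k\ge0$ for which
\[
\tau_{i,k}:=\frac{\eta L^ks}{K_i^{Q-1}}\le\frac{s}{\eta K_{i+1}}.
\]
This condition forces $k\le k_0$ for a constant $k_0$. Let $\zeta=\eta2^{-k_0-1}$.
For one such pair $(i,k)$, write $\tau=\tau_{i,k}$ and
\[
F(y)=\{z\in F_{i+1}(y):|[z,y]|\le L\tau\},\qquad U_z=\{y\in U:z\in F(y)\}.
\]

\begin{claim}\label{clm:hit}
There is a set $R\subseteq U$ with
$\sum_{z\in R}|U_z|\le\Oish\bigl(|U|s/(K_{i+1}\tau)\bigr)$ and the following
property. For every nonempty $Y\subseteq U$, if at least $\tau$ nodes $z$ satisfy
$|U_z\cap Y|\ge\zeta|Y|$, then some $z\in R$ satisfies $|U_z\cap Y|\ge\zeta|Y|/4$.
\end{claim}

\begin{claimproof}
Given $Y$, draw a tuple of $O(\log n)$ uniform elements of $Y$. By a Chernoff bound,
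some such tuple estimates $|U_z\cap Y|/|Y|$ to within $\zeta/4$ for all $z$ at once.
Let $X$ be the set of nodes whose estimate is at least $\zeta/2$. Under the
hypothesis on $Y$, we have $|X|\ge\tau$, and every node of $X$ satisfies the
conclusion.

The set $X$ is determined by the tuple, so only $n^{O(\log n)}$ sets $X$ arise.
Include each node in $R$ independently with probability
$\min\{1,c\log^2n/\tau\}$, for a large constant $c$. With high probability $R$
meets all of these sets that have size at least $\tau$. By \eqref{eq:shell} and
Markov's inequality, the bound on the sum holds with probability at least $1/2$.
\end{claimproof}

For $z\in R$ and $y\in U_z$, the ancestors of $y$ within $U_z$ lie in $[z,y]$, so
there are at most $L\tau$ of them. Apply Lemma~\ref{lem:local} to each $U_z$ with
$z\in R$. Return the parts as copies, with size bound $8L\tau$.

\subsubsection{Analysis}

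We first check (S1) and (S2). The pieces have total size $\Oish(|U|)$, and each has
$K/16\le s/s'\le K_1^Q$. For the copies belonging to $(i,k)$, let
$\sigma=s/s'=s/(8L\tau)$. The bounds on $\tau$ give
\[
\sqrt K\le\frac{\eta K_{i+1}}{8L}\le\sigma\le K_i^{Q-1}.
\]
Thus (S1) and the bound on $|H_U|$ hold for small $\kappa$. The last inequality says
that $K_i\ge\sigma^{1-\rho}$, and we also have $L^2=K^{\delta/2}\le\sigma^\delta$.
Therefore
\[
\frac{s}{K_{i+1}\tau}=\frac{8L^2\sigma}{K_i}\le8\sigma^{\rho+\delta}.
\]
There are $O(1)$ pairs $(i,k)$, so Claim~\ref{clm:hit} gives (S2).

For (S3), let $\pi$ be a taut chain satisfying its hypothesis. Suppose for
contradiction that $|\pi|>\lambda\ell$, where $\lambda$ is a sufficiently large
power of $\log n$. By the construction of the pieces, for each $i$-slab and each
value of $t$ used there,
\begin{equation}\label{eq:count}
\bigl|\{y\in\pi\text{ in the slab}:|N_i(y)|\le t\}\bigr|
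\le\Oish\bigl(\ell\,(t/s)^{1/Q}\bigr).
\end{equation}
Take $t=s/K_i^Q$ and sum over the $O(K_i)$ slabs and over $i$. This shows that only
$\Oish(\ell)$ nodes $y\in\pi$ have $|N_i(y)|\le s/K_i^Q$ for some $i$. Discard them.
From the remaining nodes, form $T$ consecutive segments $\pi_1,\dots,\pi_T$, each
with exactly $\ell^*\ge\lambda\ell/(3T)$ nodes.

\begin{claim}\label{clm:many}
For some $i<T$, there are at least $\tau_{i,0}$ nodes $z$ such that
$z\in F_{i+1}(y)$ for at least $\eta\ell^*$ nodes $y\in\pi_{i+1}$.
\end{claim}

\begin{claimproof}
Independently for each $i$, choose $y_i\in\pi_i$ uniformly, and then
$z_i\in N_i(y_i)$ uniformly.

We first show that no value of $z_i$ is likely. For any node $z$, the probability
that $z_i=z$ is at most the sum of $1/(\ell^*|N_i(y)|)$ over the nodes $y\in\pi_i$
in the $i$-slab of $z$. The terms with $|N_i(y)|>s/K_i^{Q-1}$ contribute at most
$K_i^{Q-1}/s$. Every other term has $t/2<|N_i(y)|\le t$ for one of the $O(\log n)$
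values of $t$ in \eqref{eq:count}. Since $t\ge s/K_i^Q$, the terms for one value of
$t$ contribute at most
\[
\Oish\Bigl(\frac{\ell\,(t/s)^{1/Q}}{\ell^*\,t}\Bigr)
\le\Oish\Bigl(\frac{\ell}{\ell^*}\Bigr)\cdot\frac{K_i^{Q-1}}{s}.
\]
For large enough $\lambda$, it follows that
\begin{equation}\label{eq:spread}
\Pr[z_i=z]\le2K_i^{Q-1}/s.
\end{equation}

Next we show that $z_1\le z_T$ is unlikely. The chain is taut, so the interval
$[y_1,y_T]$ contains none of the nodes whose stars form $H_U$. Hence
$|[y_1,y_T]|\le s/K_1$. By \eqref{eq:close}, we get $|[z_1,y_T]|\le2s/K_1$. Given
$z_1$ and $y_T$, the node $z_T$ is uniform among more than $s/K^Q$ ancestors of
$y_T$. So
\[
\Pr[z_1\le z_T]\le2K^Q/K_1\le1/2.
\]
By transitivity and a union bound, some $i<T$ has
$\Pr[z_i\not\le z_{i+1}]\ge1/(2T)=4\eta$.

We always have $z_i\le y_{i+1}$. Conditioned on $z_i\notin F_{i+1}(y_{i+1})$, the
event $z_i\not\le z_{i+1}$ therefore has probability less than $\eta$. Hence
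$\Pr[z_i\in F_{i+1}(y_{i+1})]\ge3\eta$. The nodes $z_i$ and $y_{i+1}$ are
independent, so $z_i$ has the property in the claim with probability at least
$2\eta$. By \eqref{eq:spread}, at least $\eta s/K_i^{Q-1}=\tau_{i,0}$ nodes have
that property.
\end{claimproof}

Fix this $i$, and say that $y\in\pi_{i+1}$ \emph{accepts} $z$ if $z\in F_{i+1}(y)$.
We construct sets $Z_0,Z_1,\dots$ such that $|Z_k|\ge\tau_{i,k}$, and each node of
$Z_k$ is accepted by at least $\eta2^{-k}\ell^*$ nodes. Claim~\ref{clm:many}
supplies $Z_0$.

For $z\in Z_k$, let $y(z)$ be a median, along the chain, of the nodes that accept
$z$. Suppose that some $z\in Z_k$ has $|[z,y(z)]|>L\tau_{i,k}$. Then we put
$Z_{k+1}=[z,y(z)]$. By \eqref{eq:shell}, every node of $Z_{k+1}$ is accepted by each
$y\ge y(z)$ that accepts $z$, so the invariant holds. Moreover
$Z_{k+1}\subseteq F_{i+1}(y(z))$, and so $\tau_{i,k+1}\le s/(\eta K_{i+1})$.

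The process therefore stops at a pair $(i,k)$ that was used to define copies. At
that point every $z\in Z_k$ has $|[z,y(z)]|\le L\tau_{i,k}$. So $U_z$ contains all
the nodes up to $y(z)$ that accept $z$, and $|U_z\cap\pi_{i+1}|\ge\zeta\ell^*$. By
Claim~\ref{clm:hit}, some $z\in R$ has $|U_z\cap\pi|\ge\zeta\ell^*/4$.

On the other hand, $\pi$ meets only $O(\log^3n)$ of the copies that partition $U_z$,
and it has at most $\ell$ nodes in each. For large enough $\lambda$ this is a
contradiction. This proves (S3) and Lemma~\ref{lem:interval}. \qed

\subsection{Reduction from Hopsets to Partial Orders}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
We treat an undirected edge as two opposite arcs.

\emph{Long paths.} By random sampling, some set of $\Oish(n/\Lambda)$ nodes meets a
shortest path for every pair at distance exactly $\Lambda$. Add a hopset edge for
each reachable pair of these nodes. A pair at distance more than $2\Lambda$ now has
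a shortest path made of one such edge and two subpaths of length at most $\Lambda$.
It therefore suffices to handle pairs at distance at most $\Lambda$.

\emph{One round.} Let $H$ be the current hopset, and let $D=C\ell q\log n$ for a
large constant $C$. For each pair at distance at most $\Lambda$, fix a shortest path
in $G\cup H$ with the fewest edges. Keep the paths that have more than $D$ edges. We
will add $\Oish(f/\Lambda)$ edges so that each of these pairs has a shortest path
with at most $7/8$ as many edges. After $O(\log n)$ such rounds, the lemma follows.

Choose $V'\subseteq V$ with $|V'|\le2n/q$ so that every $O(q\log n)$ consecutive
nodes of a kept path include a node of $V'$. A random set works with positive
probability. Order $V'\times\{0,\dots,2\Lambda-1\}$ by
\[
(u,i)\le(v,j)\quad\Longleftrightarrow\quad\dist_G(u,v)\le j-i,
\]
and take the set $H^*$ given by the hypothesis. Select each element of this order
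independently with probability $\min\{1,C\log n/\Lambda\}$. For each edge
$((u,i),(v,j))\in H^*$ with a selected endpoint and $u\ne v$, add $(u,v)$ to $H$ with
weight $\dist_G(u,v)$. The expected number of new edges is $\Oish(f/\Lambda)$.

\emph{Bypasses preserve distance.} Fix a kept path $v_0,\dots,v_k$. For each
\emph{shift} $a\in\{0,\dots,\Lambda-1\}$, its nodes in $V'$ give a chain of elements
$(v_t,\,a+\dist_G(v_0,v_t))$. Consider a bypass of this chain from the element of
$v_i$ to the element of $v_j$. We say that it \emph{spans} the edges of the path
between $v_i$ and $v_j$. Its \emph{centre} $(z,c)$ is its middle element, or its
first element if it has only one edge. By the definition of the order,
\[
\dist_G(v_i,z)+\dist_G(z,v_j)\le\dist_G(v_i,v_j),
\]
so equality holds. This has two consequences. If the centre is selected, then the
new edges give a shortest path from $v_i$ to $v_j$ with at most two hops. Also
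$c=a+\dist_G(v_0,z)$, so bypasses for different shifts have different centres.

\emph{Most edges are spanned.} For a fixed shift, consider the chain elements that
are not strictly between the ends of any bypass. They form a taut chain, so there
are at most $\ell$ of them. By the choice of $V'$, only $O(\ell q\log n)\le k/8$
edges of the path are not spanned. Hence at least $3k/4$ edges are each spanned for
at least half of the shifts.

Each of these edges is spanned by bypasses with at least $\Lambda/2$ distinct
centres. With high probability, each is therefore spanned by a bypass whose centre
is selected. This holds for all kept paths at once. By Markov's inequality, we may
also assume that the number of new edges is $\Oish(f/\Lambda)$.

Take a minimal family of bypasses with selected centres that spans these $3k/4$
edges. When the family is listed along the path, its odd members span disjoint sets
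of edges, and so do its even members. One of the two subfamilies spans at least
$3k/8$ edges. Each member replaces at least three edges by at most two, so using
this subfamily saves at least $k/8$ edges.
\end{proof}

\end{document}
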